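# Near coherence of filters with arbitrarily large continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the principle of near coherence of filters (NCF) is consistent with arbitrarily large continuum, and we determine the pairs $(\mathfrak d,\mathfrak c)$ compatible with it. In particular, NCF does not imply $\mathfrak d=\mathfrak c$. Our models satisfy $\operatorname{cf}(\operatorname{Sym}(\omega))=\aleph_1<\mathfrak d$, which answers a question of Banakh, Repovš and Zdomskyy. The proof uses a new proper $\aleph_2$-c.c. forcing that preserves P-points and takes the place of a countable support iteration of arbitrary length.

## 1. Introduction

Ultrafilters on $\omega$ are assumed nonprincipal. Two of them, $\mathcal U$ and $\mathcal V$, are *nearly coherent* if $f(\mathcal U)=f(\mathcal V)$ for some finite-to-one $f:\omega\to\omega$. Blass's principle NCF says that any two ultrafilters are nearly coherent.

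NCF implies that $\mathfrak u<\mathfrak d$, that there are no Q-points, and that every ultrapower $\omega^\omega/\mathcal U$ has cofinality $\mathfrak d$ [2]. It is equivalent to each of the following statements (see [3]):

- The Čech–Stone remainder of $[0,\infty)$ has exactly one composant.
- The ideal of compact operators on $\ell^2$ is not the sum of two smaller ideals.

Write $\operatorname{cf}(\operatorname{Sym}(\omega))$ for the least length of a chain of proper subgroups covering $\operatorname{Sym}(\omega)$. Mildenberger and Shelah [15] proved that it can exceed the groupwise density number $\mathfrak g$. Brendle and Losada [9] proved $\mathfrak g\le\operatorname{cf}(\operatorname{Sym}(\omega))$ in ZFC. The inequality $\mathfrak u<\mathfrak g$ implies both NCF and $\operatorname{cf}(\operatorname{Sym}(\omega))=\mathfrak d$. Banakh, Repovš and Zdomskyy [1] proved that NCF makes a variant of this cofinality equal to $\mathfrak d$, and asked whether NCF implies $\operatorname{cf}(\operatorname{Sym}(\omega))=\mathfrak d$.

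### Previous results

Blass and Shelah proved NCF consistent [5] and showed that it holds in the Miller model [6]. It also holds in the Matet model [4]. Mildenberger and Shelah [16] obtained NCF without the filter dichotomy, and hence without $\mathfrak u<\mathfrak g$.

To my knowledge, all previous models of NCF come from countable support iterations and satisfy $\mathfrak d=\mathfrak c=\aleph_2$. Such iterations cannot make the continuum larger; see [8] for problems about large continuum.

Some consequences of NCF have been obtained with larger values.

- Blass and Shelah [7] obtained $\mathfrak u<\mathfrak d$ with arbitrary regular uncountable values. These models have infinitely many near-coherence classes [14].
- Mildenberger and Shelah [17] made the cofinalities of all ultrapowers of $\omega$, and that of $\operatorname{Sym}(\omega)$, larger than $\mathfrak b^+$.
- Judah and Shelah [13] obtained large continuum without rapid filters, but with $\mathfrak d=\aleph_2$.

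In the other direction, Shelah's theorem $\mathfrak g\le\mathfrak b^+$ [18] shows that $\mathfrak u<\mathfrak g$ implies $\mathfrak c=\mathfrak u^+$. We show that NCF imposes no such bound.

### New results

**Theorem A.** Assume CH, and let $\Lambda$ be an ordinal with $\operatorname{cf}(\Lambda)\ge\aleph_2$. There is a proper $\aleph_2$-c.c. forcing $\mathbb P_\Lambda$ that preserves P-points and forces NCF together with
$$\mathfrak u=\mathfrak g=\operatorname{cf}(\operatorname{Sym}(\omega))=\aleph_1,\qquad \mathfrak d=\operatorname{cf}(\Lambda),\qquad \mathfrak c=(|\Lambda|^{\aleph_0})^V.$$

Taking $\Lambda$ to be the ordinal sum $\mu+\lambda$ gives the following.

**Corollary B.** Assume GCH. Let $\lambda\ge\aleph_2$ be regular, and let $\mu\ge\lambda$ be a cardinal of uncountable cofinality. Some cofinality-preserving extension satisfies NCF, $\mathfrak d=\lambda$ and $\mathfrak c=\mu$.

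The restrictions on $\lambda$ and $\mu$ are necessary. Under NCF, $\mathfrak d$ exceeds $\mathfrak u$ and is the cofinality of a linear order, while $\mathfrak c\ge\mathfrak d$ and $\operatorname{cf}(\mathfrak c)>\omega$ always hold.

Theorem A answers the question of [1] negatively. It also shows that the nonexistence of Q-points is consistent with arbitrarily large $\mathfrak d$. It does not decide whether NCF is consistent with $\mathfrak u>\aleph_1$, or whether $\mathfrak u<\mathfrak g$ is consistent with $\mathfrak c>\aleph_2$.

### The method

The forcing adds sets $X_\nu\subseteq\omega$ for $\nu<\Lambda$. A condition describes countably many of them as functions of one sequence of ordinals. When the ordinal $\alpha$ occurs in the sequence, the coordinates below $\alpha$ act and the others wait. This imitates an iteration. However, the output at a coordinate depends only on the times at which that coordinate acts, and this gives the chain condition of a product. A rule specifying when an ordinal may first occur makes a Ramsey theorem possible for infinitely many coordinates.

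The block structure is inspired by Matet forcing [4]. The coherent idempotents in Section 5 follow the method of Gowers [11] and of Farah, Hindman and McLeod [10]. The interval arguments in Proposition 5.5 and Section 6 adapt those used for the Miller model [6]. We use standard facts about proper forcing and about the semigroup of ultrafilters on a semigroup [12].

Fix $\Lambda$ as in Theorem A, and assume CH in $V$. Every ordinal is the set of its predecessors, and $q\le p$ means that $q$ is stronger.

## 2. The forcing

### Frames

A *frame* is a sequence $L=(L_0\subseteq L_1\subseteq\cdots)$ of finite subsets of $\Lambda+1$ with $0,\Lambda\in L_0$. Its *letters* are the elements of $A_L=\bigcup_nL_n$. Its *coordinates* are the elements of $S_L=A_L\setminus\{\Lambda\}$.

For $\alpha\le\Lambda$ put $\lceil\alpha\rceil_L=\min(A_L\setminus\alpha)$. We also apply this operation pointwise to sets and sequences. If $\nu\in S_L$, then $\lceil\alpha\rceil_L>\nu$ if and only if $\alpha>\nu$.

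For a finite or infinite sequence $x$ of letters and $\nu\in S_L$, put
$$x_\nu=\{n:x(n)>\nu\}.$$
A sequence of given length is determined by these sets.

The letters *available* after a finite sequence $s$ are
$$\operatorname{Av}_L(s)=L_0\cup\bigcup_{m<|s|}\{\gamma\in L_{m+1}:\gamma<s(m)\}\ \subseteq\ L_{|s|}.$$
This set can only grow if $s$ is extended or its entries are increased. Put
$$\operatorname{Bad}_L(x)=\{x(n):x(n)\notin\operatorname{Av}_L(x{\restriction}n)\}.$$

A sequence $x$ is *legal* if $\operatorname{Bad}_L(x)=\emptyset$. The legal infinite sequences form a compact set $[L]\subseteq\prod_nL_n$. A *node* is a legal finite sequence ending with $\Lambda$.

### Morphisms

Let $(k_n)$ be a nondecreasing unbounded sequence in $\omega$. A map $f:\mathcal P(\omega)\to\mathcal P(\omega)$ is *causal* for $(k_n)$ if, for all $a$ and $n$:

- $f(a)\cap k_n$ depends only on $a\cap n$;
- if $n\notin a$, then $f(a)\cap[k_n,k_{n+1})=\emptyset$.

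It is *alive at $n$* if $f(a)\cap[k_n,k_{n+1})\ne\emptyset$ whenever $n\in a$. An *output map* is a map that is causal for some sequence and, for that sequence, alive at all large $n$. Output maps are continuous, so there are $2^{\aleph_0}$ of them.

A *block system* is a sequence $k_0\le j_0<k_1\le j_1<\cdots$ in $\omega$. A *block map* for it is a map $f$ that is causal for $(k_n)$ and satisfies $j_n\in f(a)$ whenever $n\in a$.

Let $L,M$ be frames with $A_L\subseteq A_M$. A *morphism* $\varphi:M\to L$ is a map $A_M^\omega\to A_L^\omega$ with the following two properties.

**(M1)** There are block maps $\varphi_\nu$ for $\nu\in S_L$, all for the same block system, such that $\varphi(x)_\nu=\varphi_\nu(x_\nu)$ for all $x$.

**(M2)** $\operatorname{Bad}_L(\varphi(x))\subseteq\lceil\operatorname{Bad}_M(x)\rceil_L$ for all $x\in A_M^\omega$.

By (M1), $\varphi(x){\restriction}k_n$ depends only on $x{\restriction}n$, and $\varphi(x)(j_n)=\lceil x(n)\rceil_L$. Note that $n\le k_n\le j_n$. By (M2), $\varphi$ maps $[M]$ into $[L]$.

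If $f$ and $g$ are block maps for $(k_n,j_n)$ and $(k'_n,j'_n)$, then $f\circ g$ is a block map for $(k_{k'_n},j_{j'_n})$. Hence morphisms compose. Similarly, $f\circ g$ is an output map if $f$ is an output map and $g$ is a block map.

**Lemma 2.1.** Suppose $\varphi:A_L^\omega\to A_L^\omega$ satisfies (M1), and the fixed initial segment $\varphi(x){\restriction}k_0$ is legal. Suppose that for all $x$, $n$ and $k\in[k_n,k_{n+1})$,
$$\varphi(x)(k)\in\operatorname{Av}_L(\varphi(x){\restriction}k)\cup\operatorname{Av}_L(x{\restriction}n)\cup\{x(0),\dots,x(n)\}.$$
Then $\varphi$ is a morphism $L\to L$.

*Proof.* For $m<n$ we have $\varphi(x)(j_m)=x(m)$ and $m\le j_m<k_n$. Therefore $\operatorname{Av}_L(x{\restriction}n)\subseteq\operatorname{Av}_L(\varphi(x){\restriction}k_n)$. Each of $x(0),\dots,x(n)$ belongs to $\operatorname{Av}_L(x{\restriction}n)$ or to $\operatorname{Bad}_L(x)$. This gives (M2). ∎

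### Conditions

A condition of $\mathbb P=\mathbb P_\Lambda$ is a pair $p=(L,(p_\nu)_{\nu\in S_L})$, where $L$ is a frame and each $p_\nu$ is an output map. Write $S_p=S_L$.

For a condition $q$ with frame $M$, put $q\le p$ if there is a morphism $\varphi:M\to L$ such that
$$q_\nu=p_\nu\circ\varphi_\nu\qquad\text{for all }\nu\in S_L.$$
This is a preorder. If $A_M=A_L$, then $p$ and $\varphi:M\to L$ determine $q$, and we write $q=p\varphi$.

Let $t$ be a node of $L$ of length $n$, and put $L^{[n]}=(L_{n+i})_{i<\omega}$. Since $\operatorname{Av}_L(t)=L_n$,
$$\operatorname{Bad}_L(t^\frown x)=\operatorname{Bad}_{L^{[n]}}(x).\tag{1}$$
Thus $x\mapsto t^\frown x$ is a morphism $L^{[n]}\to L$. Denote the resulting extension of $p$ by $p/t$. If $t\subseteq t'$ are nodes, then $p/t'\le p/t$.

**Lemma 2.2.** Suppose $q\le p$ via $\varphi$, and $s$ is a node of the frame of $q$ of length $n+1$. Then $t=\varphi(s^\frown0^\omega){\restriction}(j_n+1)$ is a node and $q/s\le p/t$. Consequently, for each $N$, the conditions $p/t$ with $|t|>N$ are predense below $p$.

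*Proof.* The sequence $t$ is legal and ends with $\Lambda$. All values of the morphism $x\mapsto\varphi(s^\frown x)$ begin with $t$, and its first block begins after $t$. Delete this initial segment. By (1), the result is a morphism witnessing $q/s\le p/t$. For the last assertion take $s=0^N{}^\frown\Lambda$. ∎

## 3. The chain condition and separation

Say that $p$ and $p'$ *agree* if $p_\nu=p'_\nu$ for all $\nu\in S_p\cap S_{p'}$.

**Lemma 3.1.** Conditions that agree are compatible. Hence $\mathbb P$ is $\aleph_2$-c.c.

*Proof.* Let their frames be $L$ and $L'$. Put
$$M_n=\{\alpha\in L_n\cup L'_n:\ \lceil\alpha\rceil_L\in L_n\text{ and }\lceil\alpha\rceil_{L'}\in L'_n\}.$$
Then $M$ is a frame with $A_M=A_L\cup A_{L'}$. Let $q$ have frame $M$ and the output maps of $p$ and $p'$. By symmetry, it suffices to show that $x\mapsto\lceil x\rceil_L$ is a morphism $M\to L$. It satisfies (M1) with identity block maps.

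For (M2), let $y=\lceil x\rceil_L$ and $\beta\in\operatorname{Bad}_L(y)$. Let $n$ be the first position of $\beta$ in $y$, so that $\beta\notin\operatorname{Av}_L(y{\restriction}n)$.

Suppose $x(n)\in\operatorname{Av}_M(x{\restriction}n)$. Since $\beta\notin L_0$, we have $x(n)\notin M_0$. So some $m<n$ satisfies $x(m)>x(n)$ and $x(n)\in M_{m+1}$. Then $\beta\in L_{m+1}$ and $y(m)\ge\beta$. The choice of $n$ gives $y(m)>\beta$, so $\beta$ is available at $n$, a contradiction. Hence $x(n)\in\operatorname{Bad}_M(x)$, as required.

By CH and the $\Delta$-system lemma, any $\aleph_2$ conditions include $\aleph_2$ whose coordinate sets form a $\Delta$-system and which pairwise agree. ∎

It follows that for every $\nu<\Lambda$ the conditions with $\nu\in S_p$ are dense. For a generic filter $G$ put
$$X_\nu=\bigcup\{p_\nu(\emptyset):p\in G,\ \nu\in S_p\}.$$

Suppose $p_\nu$ is causal for $(k_n)$. Every value of $p_\nu$ meets $k_0$ in exactly $p_\nu(\emptyset)$. If $q\le p$, then $q_\nu(\emptyset)$ is a value of $p_\nu$. Therefore
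$$p\Vdash X_\nu\subseteq\bigcup_{a\subseteq\omega}p_\nu(a),\qquad p/t\Vdash X_\nu\cap k_{|t|}=p_\nu(t_\nu).\tag{2}$$
Nodes end with $\Lambda$, and $p_\nu$ is eventually alive. So Lemma 2.2 and (2) show that $X_\nu$ is infinite.

For an infinite set $Z=\{z_0<z_1<\cdots\}\subseteq\omega$, the *$Z$-intervals* are the intervals $(z_i,z_{i+1}]$. Two sets are *$Z$-separated* if only finitely many $Z$-intervals meet both.

**Lemma 3.2.** Suppose $p$ and $p'$ agree, and $\alpha\in S_p$ and $\beta\in S_{p'}$ are both larger than every element of $S_p\cap S_{p'}$. For every infinite $Z\subseteq\omega$, some common extension forces that $X_\alpha$ and $X_\beta$ are $Z$-separated.

*Proof.* Let the frames be $L,L'$, and let $p_\alpha,p'_\beta$ be causal for $(k_n),(k'_n)$. Choose $n_0<n_1<\cdots$ with $\alpha\in L_{n_0}$ and $\beta\in L'_{n_0}$. Choose them so far apart that no $Z$-interval meets two of the intervals
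$$E_i=[k_{n_i},k_{n_i+1})\ \ (i\text{ odd}),\qquad E_i=[k'_{n_i},k'_{n_i+1})\ \ (i>0\text{ even}).$$

Define $\varphi:L\to L$ and $\varphi':L'\to L'$ by the following table, with value $0$ at all other positions.

| position | $n_0$ | $n_{2i+1}$ | $n_{2i+2}$ |
|---|---|---|---|
| $\varphi(x)$ | $\Lambda$ | $x(i)$ | $\min(x(i),\alpha)$ |
| $\varphi'(x)$ | $\Lambda$ | $\min(x(i),\beta)$ | $x(i)$ |

Both satisfy (M1), with block $i$ beginning at $n_{2i+1}$. The initial $\Lambda$ makes $\alpha$, respectively $\beta$, available. So both are morphisms by Lemma 2.1.

For a common coordinate $\nu$ we have $\nu<\alpha,\beta$, and hence $\varphi_\nu=\varphi'_\nu$. Thus $p\varphi$ and $p'\varphi'$ agree and have a common extension. By (2), it forces
$$X_\alpha\subseteq^*\bigcup_{i\text{ odd}}E_i,\qquad X_\beta\subseteq^*\bigcup_{i>0\text{ even}}E_i.\qquad∎$$

**Proposition 3.3.** In $V[G]$, let $Y\subseteq\Lambda$ be unbounded, and let $Z\in V$ be an infinite subset of $\omega$. There are $\alpha,\beta\in Y$ such that $X_\alpha$ and $X_\beta$ are $Z$-separated.

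*Proof.* Let $p$ force that $\dot Y$ is unbounded. Since $\operatorname{cf}(\Lambda)\ge\aleph_2$, we can recursively choose $p^i\le p$ and $\alpha_i\in S_{p^i}$, for $i<\omega_2$, such that $p^i\Vdash\alpha_i\in\dot Y$ and $\alpha_i$ exceeds all coordinates of earlier conditions.

Pass to a $\Delta$-system of pairwise agreeing conditions, and take indices $h<i<j$ in it. The root is contained in $S_{p^h}$, so it lies below $\alpha_i$ and $\alpha_j$. Apply Lemma 3.2 to $p^i$ and $p^j$. ∎

## 4. Fusion

**Lemma 4.1.** Let $p$ have frame $L$. Let $n<\omega$, let $R\subseteq A_L$ be finite, and let $D$ be dense open. There is $q\le p$, with frame $M$ and witnessing morphism $\theta$, such that:

1. $M_i=L_i$ for $i\le n$, and $R\subseteq M_{n+1}$;
2. the block system of $\theta$ has $k_i=i$ for $i\le n$;
3. $q/t\in D$ for every node $t$ of $M$ of length $n+1$.

*Proof.* **A common tail.** There are finitely many nodes $t$ of $L$ of length $n+1$. All the conditions $p/t$ have frame $K=L^{[n+1]}$.

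Suppose we are given a morphism $\psi:K'\to K$ and output maps $g_\nu$ for $\nu\in S_{K'}\setminus S_L$. For each $t$, let $r_t\le p/t$ have frame $K'$, maps $(p/t)_\nu\circ\psi_\nu$ on $S_L$, and maps $g_\nu$ elsewhere.

We can choose these data so that every $r_t$ belongs to $D$. Start with the identity and treat the nodes one at a time. When the current $r_t$ is extended into $D$ via $\psi'$, compose $\psi$ and the maps $g_\nu$ with $\psi'$, and adjoin the new output maps. This strengthens all the $r_t$ simultaneously.

Finally replace all $r_t$ by $r_t/(0^N{}^\frown\Lambda)$ for a large $N$. We may thus assume $L_{n+1}\cup R\subseteq K'_0$. Put
$$M=(L_0,\dots,L_n,K'_0,K'_1,\dots).$$

**Definition of $\theta$.** Let $(k_i,j_i)$ be the block system of $\psi$. Put $J_n=n$ and $J_{n+1+i}=n+1+j_i$. For $y\in A_M^\omega$, define
$$y^-(i)=y(n+1+i),\qquad z=0^n{}^\frown\Lambda^\frown\psi(y^-),$$
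$$h(k)=\max\{y(m):m\ge n,\ J_m\le k\}\quad(k\ge n).$$
Note that $z(J_m)\ge y(m)$ for $m\ge n$. Set
$$\theta(y)(k)=\begin{cases}\lceil y(k)\rceil_L&k<n,\\ \min\bigl(z(k),\lceil h(k)\rceil_L\bigr)&k\ge n.\end{cases}$$

For $a\subseteq\omega$ let $a^-=\{i:n+1+i\in a\}$. The coordinate maps of $\theta$ are
$$\theta_\nu(a)=(a\cap n)\cup\Bigl(\bigl(\{n\}\cup(n+1+\psi_\nu(a^-))\bigr)\setminus J_{\min(a\setminus n)}\Bigr),$$
where the second part is empty if $a\subseteq n$. These are block maps. Their blocks begin at $0,1,\dots,n,\ n+1+k_0,\ n+1+k_1,\dots$, and their distinguished positions are $0,\dots,n-1,J_n,J_{n+1},\dots$. This proves (M1) and clause 2.

**Verification of (M2).** Let $\beta=\theta(y)(k)$, and assume $\beta\notin\lceil\operatorname{Bad}_M(y)\rceil_L$. We show that $\beta\in\operatorname{Av}_L(\theta(y){\restriction}k)$.

*Case 1: $k<n$, or $k\ge n$ and $\beta=\lceil h(k)\rceil_L$.* If $k<n$, put $m=k$. Otherwise let $m\ge n$ be least with $y(m)=h(k)$.

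In both cases $\beta=\lceil y(m)\rceil_L$, so $y(m)\in\operatorname{Av}_M(y{\restriction}m)$. No larger letter occurs at a position in $[n,m)$. Hence, with $i=\min(m,n)$,
$$y(m)\in\operatorname{Av}_M(y{\restriction}i)\subseteq\operatorname{Av}_L(\theta(y){\restriction}i).$$
Thus $\beta=y(m)$, and it is available at $k\ge i$.

*Case 2: $k\ge n$ and $\beta=z(k)<\lceil h(k)\rceil_L$.* Let $\ell\in[n,k]$ be least with $h(\ell)>\beta$. Then $\ell=J_i$ for some $i$ with $y(i)>\beta$. So $\theta(y)(\ell)>\beta$, and hence $\ell<k$.

Since $M_{n+1}=K'_0$, we have $\operatorname{Bad}_{K'}(y^-)\subseteq\operatorname{Bad}_M(y)$. Property (M2) for $\psi$ gives $\beta\notin\operatorname{Bad}_K(\psi(y^-))$. Therefore some $m\in[n,k)$ satisfies $z(m)>\beta$ and $\beta\in L_{m+1}$; if $\beta\in K_0$, take $m=n$. Put $m'=\max(m,\ell)<k$. Then $\theta(y)(m')>\beta$ and $\beta\in L_{m'+1}$, as required.

**The condition.** Put $q_\nu=p_\nu\circ\theta_\nu$ for $\nu\in S_L$, and $q_\nu(a)=g_\nu(a^-)$ for the other coordinates. The frames $L$ and $M$ have the same nodes $t$ of length $n+1$. For each of them, $\theta(t^\frown x)=t^\frown\psi(x)$. Hence $q/t=r_t\in D$. ∎

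**Proposition 4.2.** Given $p$ and dense open sets $D_n$, there is $q\le p$ such that $q/t\in D_0\cap\dots\cap D_n$ for every node $t$ of length $n+1$.

If $p,\mathbb P$ and each $D_n$ belong to a countable $N\prec H(\chi)$, with $\chi$ large, we can arrange that each such $q/t$ extends a member of $N\cap D_0\cap\dots\cap D_n$. In particular, $\mathbb P$ is proper.

*Proof.* Put $p^0=p$. Obtain $p^{n+1}\le p^n$ and $\theta^n:L^{n+1}\to L^n$ from Lemma 4.1, using $n$, the set $D_0\cap\dots\cap D_n$, and a finite set $R_n$. By bookkeeping, arrange that every letter of every $L^m$ belongs to some $R_n$.

Put $M_i=L^i_i$. Then $M$ is a frame, $A_M=\bigcup_nA_{L^n}$, and $M_i=L^m_i$ for $m\ge i$.

For $m>n$ let $\theta^{n,m}=\theta^n\circ\dots\circ\theta^{m-1}$. By clause 2 of Lemma 4.1, passing from $\theta^{n,m}$ to $\theta^{n,m+1}$ changes neither the first $m$ blocks nor the outputs of the coordinate maps up to the end of those blocks. So the block systems and coordinate maps converge. The limit
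$$\theta^{n,\omega}(x)=\lim_m\theta^{n,m}(\lceil x\rceil_{L^m})\qquad(x\in A_M^\omega)$$
satisfies (M1).

For (M2), fix $x$ and $i$. Take $m>i,n$ such that all letters of $x{\restriction}i$ belong to $A_{L^m}$. Before block $i$, the sequence $\theta^{n,\omega}(x)$ agrees with $\theta^{n,m}((x{\restriction}i)^\frown0^\omega)$. Moreover,
$$\operatorname{Bad}_{L^m}((x{\restriction}i)^\frown0^\omega)=\operatorname{Bad}_M(x{\restriction}i).$$
So (M2) for the maps $\theta^{n,m}$ implies (M2) for $\theta^{n,\omega}$.

Define $q$ with frame $M$ by $q_\nu=p^n_\nu\circ\theta^{n,\omega}_\nu$ for $\nu\in S_{L^n}$. This is independent of $n$, and $q\le p^n$ for all $n$. If $t$ is a node of $M$ of length $n+1$, then $\theta^{n+1,\omega}$ leaves the initial segment $t$ unchanged and has $j_n=n$. By Lemma 2.2,
$$q/t\le p^{n+1}/t\in D_0\cap\dots\cap D_n.$$

Given $N$, carry out each individual step inside $N$, so that $p^{n+1}/t\in N$. If the $D_n$ enumerate the dense open sets in $N$, Lemma 2.2 shows that $q$ is $(N,\mathbb P)$-generic. ∎

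Thus $\mathbb P$ preserves all cofinalities and cardinals.

## 5. Preservation of P-points

### Coherent idempotents

Fix a frame $L$, and omit it from subscripts. Let $W$ be the set of eventually zero sequences in $A^\omega$, which we call *words*. The *support* of a word is its set of nonzero positions. Under pointwise maximum $\vee$, the set $W$ is a monoid.

Extend the operation to the compact space $\beta W$ of all ultrafilters on $W$ by
$$B\in u\cdot v\iff\{w:\{w':w\vee w'\in B\}\in v\}\in u.$$
This product is associative, and $u\mapsto u\cdot v$ is continuous. We identify words with principal ultrafilters. Every nonempty closed subsemigroup of $\beta W$ contains an idempotent, by the Ellis–Numakura lemma [12].

For $\alpha\in A$ let $\pi_\alpha(w)(n)=\min(w(n),\alpha)$. This is a homomorphism of $W$, and it extends to a continuous homomorphism of $\beta W$.

Let $W_\alpha$ consist of the words $w$ with largest letter $\alpha$ and $\operatorname{Bad}(w)\subseteq\{\alpha\}$. In particular, $W_\Lambda$ consists of the legal words containing $\Lambda$. Let $\Sigma_\alpha$ be the nonempty closed set of ultrafilters that contain $\{w\in W_\alpha:w{\restriction}n=0^n\}$ for every $n$. For letters $\alpha\le\beta$ we have
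$$\pi_\alpha[W_\beta]\subseteq W_\alpha,\qquad\pi_\alpha[\Sigma_\beta]=\Sigma_\alpha,\qquad\Sigma_\beta\cdot\Sigma_\alpha\subseteq\Sigma_\beta.\tag{3}$$

The first assertion holds because truncation at $\alpha$ preserves the availability of letters below $\alpha$. For the second, if $\alpha>0$, replacing every $\alpha$ by $\beta$ is a support-preserving right inverse $W_\alpha\to W_\beta$; the case $\alpha=0$ is trivial. For the third, if $\alpha<\beta$, a sufficiently late occurrence of $\beta$ makes $\alpha$ available for any word that follows it; the case $\alpha=\beta$ is immediate.

**Lemma 5.1.** There are $u_\alpha\in\Sigma_\alpha$, for $\alpha\in A$, such that
$$\pi_\alpha(u_\beta)=u_\alpha\quad\text{and}\quad u_\beta\cdot u_\alpha=u_\beta\qquad(\alpha\le\beta).$$

*Proof.* Let $u_0$ be the zero word. Suppose $\beta>0$ and $u_\alpha$ has been chosen for all letters $\alpha<\beta$. Put
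$$C_\alpha=\{v\in\Sigma_\beta:\pi_\alpha(v)=u_\alpha,\ v\cdot u_\alpha=v\}.$$
This is a closed subsemigroup. It is nonempty: by (3) choose $v\in\Sigma_\beta$ with $\pi_\alpha(v)=u_\alpha$, and then $v\cdot u_\alpha\in C_\alpha$.

If $\gamma<\alpha$ and $v\in C_\alpha$, then $\pi_\gamma(v)=u_\gamma$ and $v\cdot u_\gamma=v\cdot u_\alpha\cdot u_\gamma=v$. So the sets $C_\alpha$ decrease. Let $u_\beta$ be an idempotent in their intersection. ∎

Write $u=u_\Lambda$. The lemma gives the following rule.

**(R)** In a product $u_{\alpha_1}\cdots u_{\alpha_r}$, one may delete all factors whose index is at most some earlier index.

**Lemma 5.2.** For every $B\subseteq W$ there is a morphism $\varphi:L\to L$ that maps all legal words into $B$, or maps all legal words into $W\setminus B$.

*Proof.* We may assume $B\in u$. For finite $F\subseteq A$ containing $0$, let $T(F)$ be the set of finite products of the $u_\alpha$ with $\alpha\in F$. By (R), it is finite. Call a word $w$ *$F$-good* if $B\in w\cdot v$ for every $v\in T(F)$. Good words belong to $B$.

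Since $u\cdot v=u$ for all $v\in T(L_0)$, there is an $L_0$-good word $w_{-1}\in W_\Lambda$. We choose further words $w_0,w_1,\dots\in W_\Lambda$, each supported after its predecessor. We require that, for every legal finite sequence $s$, the word
$$w(s)=w_{-1}\vee\bigvee_{i<|s|}\pi_{s(i)}(w_i)$$
is $\operatorname{Av}(s)$-good.

Suppose this holds for length $n$. Let $s$ be legal of length $n$, let $\alpha\in\operatorname{Av}(s)$, and let $v\in T(\operatorname{Av}(s^\frown\alpha))$. All newly available letters are below $\alpha$. So (R) gives $u_\alpha\cdot v\in T(\operatorname{Av}(s))$, and hence $B\in w(s)\cdot u_\alpha\cdot v$. Since $u_\alpha=\pi_\alpha(u)$, for $u$-almost all $w$ we have
$$B\in(w(s)\vee\pi_\alpha(w))\cdot v.$$
There are only finitely many triples $(s,\alpha,v)$, so one word $w_n$ works for all of them.

Put $\varphi(x)=w_{-1}\vee\bigvee_n\pi_{x(n)}(w_n)$. This satisfies (M1), with $k_n$ the beginning of the support of $w_n$ and $j_n$ a position of $\Lambda$ in $w_n$. By (3) and Lemma 2.1, it is a morphism. ∎

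### Reading names on a compact space

Let $\dot C$ be a name for a subset of $\omega$. A condition $p$ with frame $L$ *reads $\dot C$ via* $e:[L]\to\mathcal P(\omega)$ if, for all $x\in[L]$ and all $n$:

- $e(x)\cap n$ depends only on $x{\restriction}n$;
- if $x(n)=\Lambda$, then $p/(x{\restriction}(n+1))\Vdash\dot C\cap n=e(x)\cap n$.

If $q\le p$ via $\varphi$, then $q$ reads $\dot C$ via $e\circ\varphi$. This follows from Lemma 2.2 and $n\le k_n\le j_n$.

The point of the next lemma is that $e$ is continuous also at sequences along which some coordinates stop acting.

**Lemma 5.3.** The conditions that read $\dot C$ are dense.

*Proof.* By Proposition 4.2, start with a condition $p$ such that $p/t$ decides $\dot C\cap(|t|-1)$ for every node $t$. Use the notation above for its frame $L$.

Define $\delta:W\to\mathcal P(\omega)$ as follows. For $w\in W_\Lambda$, let $t$ be the longest node that is an initial segment of $w$, and let $\delta(w)$ be the value of $\dot C\cap(|t|-1)$ decided by $p/t$. For other $w$, put $\delta(w)=\emptyset$.

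We shall choose words $z_{n,\mu}\in W_\Lambda$, for $n<\omega$ and $\mu\in L_n$, whose supports follow one another in the lexicographic order of $(n,\mu)$.

**Step 1: every such choice defines a morphism.** Fix $x\in A^\omega$ and $n$. For $\nu\in S$ put
$$\ell(\nu)=\sup\{m+1:m\in x_\nu\cap n\},\qquad r(\nu)=\min\{\gamma\in L_{\ell(\nu)}:\gamma>\nu\},$$
where $\sup\emptyset=0$. The function $\ell$ is nonincreasing, so $r$ is nondecreasing. For $\gamma\in S$ we have
$$\gamma\in\operatorname{Av}(x{\restriction}n)\iff\gamma\in L_{\ell(\gamma)}.\tag{4}$$

Say that $\nu$ *participates* in $(n,\mu)$ if $n\in x_\nu$ and $r(\nu)\le\mu$. The participants form an initial segment of $S$. Write it as $S\cap c$, where $c=c(x,n,\mu)\in A$. Define
$$\varphi(x)=\bigvee_{n<\omega}\ \bigvee_{\mu\in L_n}\pi_{c(x,n,\mu)}(z_{n,\mu}).$$

Whether $\nu$ participates depends on $x$ only through $x_\nu\cap(n+1)$. Also $c(x,n,\Lambda)=x(n)$. So (M1) holds, with $k_n$ the beginning of the support of $z_{n,0}$ and $j_n$ the last position of $\Lambda$ in $z_{n,\Lambda}$.

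By (3) and Lemma 2.1, it remains to check that
$$c\in\operatorname{Av}(x{\restriction}n)\cup\{x(0),\dots,x(n)\}.$$
Suppose not. Then $0<c<\Lambda$, and by (4), $c$ is outside the finite set $L_{\ell(c)}\cup\{x(0),\dots,x(n)\}$. Let $\nu$ be the largest member of this set below $c$. Then $x_\nu\cap(n+1)=x_c\cap(n+1)$, so $\ell(\nu)=\ell(c)$ and $r(\nu)=r(c)$. But $\nu$ participates and $c$ does not, a contradiction.

**Step 2: the morphism on legal sequences.** Suppose $x$ is legal, and let $F=\operatorname{Av}(x{\restriction}n)$. We claim that $r(\nu)$ is the least member of $F$ above $\nu$.

By (4), every member of $F$ above $\nu$ belongs to $L_{\ell(\nu)}$. So it suffices to show $r(\nu)\in F$. This is clear if $\ell(\nu)=0$. If $\ell(\nu)=m+1$, then $\nu<x(m)$ and $x(m)\in F\cap L_m$. Thus either $r(\nu)=x(m)$, or $r(\nu)$ is a member of $L_{m+1}$ below $x(m)$. In both cases $r(\nu)\in F$.

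It follows that
$$c(x,n,\mu)=\min\bigl(x(n),\ \max\{\gamma\in F:\gamma\le\mu\}\bigr).\tag{5}$$

**Step 3: choosing the words.** For finite $F\subseteq A$, let $v_F$ be the product of the $u_\gamma$, $\gamma\in F$, in increasing order. For a legal finite sequence $s$, put
$$w(s)=\varphi(s^\frown0^\omega),\qquad E(s)=\lim_{w\to w(s)\cdot v_{\operatorname{Av}(s)}}\delta(w).$$
This is an ultrafilter limit in the compact space $\mathcal P(\omega)$. Both $w(s)$ and $E(s)$ depend only on $s$ and the words $z_{i,\mu}$ with $i<|s|$.

At stage $n$, we choose $(z_{n,\mu})_{\mu\in L_n}$ so that, for every legal $s$ of length $n$ and every $\alpha\in\operatorname{Av}(s)$,
$$E(s^\frown\alpha)\cap n=E(s)\cap n,\qquad\delta(w(s^\frown\Lambda))\cap n=E(s)\cap n.\tag{6}$$

To see that this is possible, consider the Fubini power of $u$ on $W^{L_n}$, with smaller indices quantified first. It concentrates on tuples from $W_\Lambda$ with successive supports lying after all previously chosen supports.

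Fix $s$ and $\alpha$, and put $F=\operatorname{Av}(s)$ and $F'=\operatorname{Av}(s^\frown\alpha)$. As $\mu$ increases through $L_n$, the letters in (5) are nondecreasing and run through exactly $F\cap(\alpha+1)$. By Lemma 5.1, the map sending a tuple to the resulting word $w(s^\frown\alpha)$ therefore sends the Fubini power to $w(s)\cdot v_{F\cap(\alpha+1)}$.

The sets $F$ and $F'$ agree above $\alpha$, so (R) gives
$$v_{F\cap(\alpha+1)}\cdot v_{F'}=v_F.$$
Thus the limit of $E(s^\frown\alpha)$ along the Fubini power is $E(s)$. For $\alpha=\Lambda$, the limit of $\delta(w(s^\frown\Lambda))$ is also $E(s)$. Each of the finitely many requirements (6) therefore holds for almost all tuples, and the choice is possible.

Finally put $e(x)=\bigcup_n(E(x{\restriction}n)\cap n)$ for $x\in[L]$. The first part of (6) gives $e(x)\cap n=E(x{\restriction}n)\cap n$. The second part, Lemma 2.2 and the choice of $j_n$ show that $p\varphi$ reads $\dot C$ via $e$. ∎

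**Corollary 5.4.** Every $C\subseteq\omega$ in $V[G]$ has the form $\Phi((X_\nu)_{\nu\in S})$, where $S\in V$ is a countable subset of $\Lambda$ and $\Phi$ is a Borel function coded in $V$.

*Proof.* Let $p$, with frame $L$, read a name $\dot C$. Passing to some $p/t$, assume that $p_0$ is alive at every $n$. Put
$$M_n=\{\Lambda\}\cup\{\nu\in L_n\cap\Lambda:p_\nu\text{ is alive at every }i\ge n\}.$$
The identity is a morphism $M\to L$. The resulting $q\le p$ reads $\dot C$ via some $e$.

The continuous map $Q(x)=(q_\nu(x_\nu))_{\nu\in S_q}$ is injective on $[M]$. Indeed, if $\nu=x(n)<x'(n)$, then $\nu\in M_n$, so $q_\nu(x_\nu)$ and $q_\nu(x'_\nu)$ differ in block $n$. Let $\Phi=e\circ Q^{-1}$ on the compact range of $Q$, and let $\Phi=\emptyset$ elsewhere.

If $q\in G$, there are arbitrarily long nodes $t$ with $q/t\in G$. Take a sequence of such nodes with lengths tending to infinity for which $t^\frown0^\omega$ converges, say to $x\in[M]$. By (2) and the definition of reading, $Q(x)=(X_\nu)_{\nu\in S_q}$ and $e(x)=\dot C[G]$. The conclusion follows by density. ∎

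**Proposition 5.5.** Every P-point $\mathcal U$ of $V$ generates an ultrafilter in $V[G]$.

*Proof.* Given a condition and a name $\dot C$, apply Lemma 5.3. Then apply Lemma 5.2 to the set of legal words $w$ with $e(w)\in\mathcal U$. Replacing $\dot C$ by its complement if necessary, we obtain a stronger condition $p$, with frame $L$, that reads $\dot C$ via a function $e$ satisfying $e(w)\in\mathcal U$ for all legal words $w$.

There are countably many words, so some $Z\in\mathcal U$ is almost contained in every such $e(w)$. Only finitely many legal words are supported in a given finite interval. Hence we can choose $n_0<n_1<\cdots$ such that
$$Z\setminus n_{i+1}\subseteq e(w)\quad\text{for every legal }w\text{ supported in }[0,n_i].$$
For some $\varepsilon\in\{0,1\}$, the set
$$Z'=Z\cap\bigcup_i[n_{2i+\varepsilon+1},n_{2i+\varepsilon+2})$$
belongs to $\mathcal U$.

Let $\sigma(x)$ have value $x(i)$ at $n_{2i+\varepsilon}$ and value $0$ elsewhere. By Lemma 2.1, $\sigma$ is a morphism $L\to L$.

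Let $x\in[L]$ and $k\in Z\cap[n_{2i+\varepsilon+1},n_{2i+\varepsilon+2})$. Below $n_{2i+\varepsilon+2}$, the sequence $\sigma(x)$ agrees with a legal word $w$ supported in $[0,n_{2i+\varepsilon}]$. So $k\in e(w)$, and hence $k\in e(\sigma(x))$.

Thus $Z'\subseteq e(\sigma(x))$ for every $x\in[L]$. Since $p\sigma$ reads $\dot C$ via $e\circ\sigma$, Lemma 2.2 gives $p\sigma\Vdash Z'\subseteq\dot C$. ∎

## 6. Proof of Theorem A

We have proved that $\mathbb P$ is proper, is $\aleph_2$-c.c., and preserves P-points. By CH, fix a P-point $\mathcal U\in V$; it has cardinality $\aleph_1$. Work in $V[G]$, and let $\mathcal U^*$ be the ultrafilter it generates. In particular $\mathfrak u=\aleph_1$.

### Near coherence

For $\alpha<\Lambda$ let $f_\alpha(k)=|X_\alpha\cap[0,k]|$. This function is finite-to-one.

**Claim.** For every ultrafilter $\mathcal V$, we have $f_\alpha(\mathcal V)=f_\alpha(\mathcal U^*)$ for all sufficiently large $\alpha<\Lambda$.

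If equality fails at $\alpha$, there is $Z\in\mathcal U$ such that
$$N_\alpha(Z):=f_\alpha^{-1}[f_\alpha[Z]]\notin\mathcal V.$$
Suppose this happens for unboundedly many $\alpha$. Since $|\mathcal U|<\operatorname{cf}(\Lambda)$, one $Z$ works for unboundedly many of them. By Proposition 3.3, two of these, $\alpha$ and $\beta$, have $X_\alpha$ and $X_\beta$ $Z$-separated.

If $X_\alpha$ misses a $Z$-interval, then $f_\alpha$ is constant on that interval, so the interval is contained in $N_\alpha(Z)$. The same holds for $\beta$. Hence $N_\alpha(Z)\cup N_\beta(Z)$ is cofinite, although neither set belongs to $\mathcal V$. This contradiction proves the claim.

Given two ultrafilters, any sufficiently large $\alpha$ works for both. Thus NCF holds.

### The dominating number

For infinite $X\subseteq\omega$, let $\operatorname{next}_X(k)$ be the least element of $X$ above $k$. Fix an increasing $g\in\omega^\omega$ with $g(k)>k$ for all $k$. We show that
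$$\{k:\operatorname{next}_{X_\alpha}(k)>g(k)\}\in\mathcal U^*\quad\text{for all sufficiently large }\alpha.\tag{7}$$

Otherwise there are $Z\in\mathcal U$ and an unbounded $Y\subseteq\Lambda$ such that $X_\alpha$ meets $(k,g(k)]$ for all $k\in Z$ and $\alpha\in Y$. Choose $k_0<k_1<\cdots$ in $Z$ with $g(k_i)<k_{i+1}$.

The ultrafilter $\mathcal U^*$ contains the union of either the even-numbered or the odd-numbered intervals $[k_i,k_{i+1})$. So some $Z'\in\mathcal U$ misses infinitely many of these intervals. Then infinitely many $Z'$-intervals contain some $(k_i,g(k_i)]$, and each of those meets every $X_\alpha$ with $\alpha\in Y$. This contradicts Proposition 3.3 and proves (7).

By (7), fewer than $\operatorname{cf}(\Lambda)$ functions cannot be dominating. Conversely, (7) shows that the functions $\operatorname{next}_{X_\alpha}\circ\operatorname{next}_Z$, with $Z\in\mathcal U$ and $\alpha$ in a fixed cofinal subset of $\Lambda$, form a dominating family. Hence $\mathfrak d=\operatorname{cf}(\Lambda)$.

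### The continuum and the symmetric group

**Lemma 6.1.** Let $\xi<\Lambda$, let $S\in V$ be a countable subset of $\Lambda\setminus\{\xi\}$, and let $\Phi$ be a Borel function coded in $V$. Then $X_\xi\ne\Phi((X_\nu)_{\nu\in S})$.

*Proof.* Work in $V$. Suppose $p$ forces equality, with $S\cup\{\xi\}\subseteq S_p$. Take a countable $N\prec H(\chi)$ containing these objects. Apply Proposition 4.2 to its dense open sets, obtaining $q\le p$ with frame $M$.

Let $x\in[M]$ take the value $\Lambda$ infinitely often. The conditions in $N$ that are extended by some $q/t$, with $t\subseteq x$ a node, form a filter generic over $N$ and containing $p$. By (2), this filter interprets $X_\nu$ as $q_\nu(x_\nu)$ for $\nu\in S_p$. The forcing theorem in $N$ and Borel absoluteness give
$$q_\xi(x_\xi)=\Phi((q_\nu(x_\nu))_{\nu\in S}).\tag{8}$$

Let $\xi'$ be the next letter of $A_M$ above $\xi$. Choose $n\ge1$ such that $\xi,\xi'\in M_n$ and $q_\xi$ is alive at $n$. Let $x$ and $x'$ be constantly $\Lambda$, except that $x(n)=\xi$ and $x'(n)=\xi'$. Both are legal, and $x_\nu=x'_\nu$ for every coordinate $\nu\ne\xi$. But $q_\xi(x_\xi)\ne q_\xi(x'_\xi)$, contradicting (8). ∎

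In particular, the sets $X_\xi$ are distinct. Therefore $\mathfrak c=\mathfrak c^{\aleph_0}\ge(|\Lambda|^{\aleph_0})^V$. Corollary 5.4 gives the reverse inequality.

For $\xi<\omega_1$, let $H_\xi$ consist of the permutations of $\omega$ of the form $\Phi((X_\nu)_{\nu\in S})$, where $\Phi$ is a Borel function coded in $V$, and $S\in V$ is countable and disjoint from $[\xi,\omega_1)$. Composition and inversion are Borel, so the $H_\xi$ form an increasing chain of subgroups.

By Corollary 5.4, applied to codes for graphs, their union is $\operatorname{Sym}(\omega)$. By Lemma 6.1, the permutation that interchanges $2k$ and $2k+1$ for $k\in X_\xi$, and fixes everything else, does not belong to $H_\xi$. So each $H_\xi$ is proper, and $\operatorname{cf}(\operatorname{Sym}(\omega))\le\aleph_1$.

Finally, $\aleph_1\le\mathfrak g\le\operatorname{cf}(\operatorname{Sym}(\omega))$ by [9], so both cardinals equal $\aleph_1$. This completes the proof of Theorem A. ∎
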